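# Limit theorems for perimeter-penalized set estimators and total variation denoising in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit law of the set that maximizes empirical excess mass minus a multiple of the perimeter, over all Borel sets in the plane. Magnified at different rates along and across the true boundary, its boundary converges to a universal stationary random curve, displaced by a curvature term. These sets are the level sets of the total variation estimator, so we also obtain the pointwise limit law of two-dimensional total variation denoising, for densities and for images. When bias and noise are balanced, the rate is $n^{-2/7}$. We derive the exact asymptotic area of the error set, confidence intervals and an asymptotically distribution-free test for a set.

## 1. Introduction

Let $X_1,\dots,X_n$ be i.i.d. random vectors in $\mathbb R^2$ with a bounded density $f$. For $t>0$, the level set $K(t)=\{f>t\}$ maximizes the excess mass $\int_E(f-t)$ over all Borel sets $E$. To estimate it by the same principle, one must either restrict the class of sets or charge for the length of the boundary. We take the second route and consider

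$$K_n(t)\in\arg\max_E\Big\{\int_E(f_n-t)-\lambda\operatorname{Per}(E)\Big\},\qquad \lambda=\lambda_n\to0. \tag{1}$$

Here $f_n$ is the empirical measure, with each atom spread over a distance too small to affect the limit. The sets (1) fit together. If

$$\hat f_n=\arg\min_u\Big\{\frac12\int(u-f_n)^2+\lambda\operatorname{TV}(u)\Big\}$$

is the total variation estimator of Rudin, Osher and Fatemi [25], then $\{\hat f_n>t\}$ solves (1) for every $t>0$; see [2].

Our main result describes $\partial K_n(t)$ near a point $z_0\in\partial K(t)$. For $\lambda=cn^{-2/7}$, it oscillates with amplitude of order $n^{-2/7}$ over distances of order $n^{-1/7}$. After magnification and centering, it converges to a stationary process $Z$. Formally, with $W$ a planar white noise,

$$Z=\arg\max_h\Big\{\int\!\!\int_0^{h(x)}W(dx,dy)-\frac12\int\big(h'^2+h^2\big)\,dx\Big\}. \tag{2}$$

It follows that

$$n^{2/7}\big(\hat f_n(z_0)-f(z_0)\big)\ \xrightarrow{d}\ c\operatorname{div}\frac{\nabla f}{|\nabla f|}(z_0)+c^{-1/6}f(z_0)^{1/3}|\nabla f(z_0)|^{1/2}\,Z(0).$$

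If the variable $x$ is deleted from (2), what remains is a multiple of Chernoff's random variable. Thus $Z(0)$ is its planar counterpart.

The usual argmax argument is not available. The maximum in (2) is infinite, because every dyadic scale contributes about equally to it. We must show that the small scales change the value of the maximum but, asymptotically, not its location.

Discrete versions of (2), without the term $h^2$, were studied by Otto, Palmieri and Wagner [21] and by Dembin, Elboim and Peled [6]; see also [20]. In particular, [21] proves tightness of the maximizers as the mesh tends to zero. We need convergence, and prove it here. We borrow the combination of shearing and concentration from [5, 6, 21], and the counting argument behind Lemma 4 from [21]. Steering a maximizer through a prescribed region, as in Lemma 5, is an idea used by Gwynne and Miller [10] for a different random metric. Our geometric estimates use the triangle decomposition of Leighton and Shor [17]. They are related to the regularity theory of Ried and Wagner [24] and the linearization of the perimeter in [4].

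Section 2 gives the statistical background and the two models that we treat. Section 3 introduces the magnification and the approximations to (2). Section 4 contains the results and examples, and Section 5 the proofs.

## 2. Statistical motivation

Asymptotic inference rests on a local analysis of a criterion near the true parameter. Einmahl and Khmaladze [8], building on [13], developed such an analysis for a parameter that is a set. They proved a central limit theorem for the empirical process near its boundary, with the excess mass estimator [11, 23] as a motivating example. Berthet and Einmahl [1] then found the limit law of that estimator, at rate $n^{-1/3}$, for Donsker classes of convex sets satisfying a quadratic margin condition.

These results require a small class known to contain the true set. The estimator (1) requires no such class, and can be found by convex optimization. Its local criterion, however, has no limit in $\ell^\infty$.

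Limit laws for total variation denoising are known in dimension one. Mammen and van de Geer [19] obtained Chernoff's distribution at points of strict monotonicity, and Ghoshal, Goswami and Chatterjee [9] recently treated flat stretches. In dimension two there are risk bounds [3, 12] and, for piecewise constant signals, pointwise error bounds [27]. We know of no earlier limit law in the plane.

We treat two models. In both,

$$f_n(z)=\frac1{nb^2}\sum_{i=1}^nY_i\,k\Big(\frac{z-X_i}b\Big).$$

*Density model.* The $X_i$ are as in Section 1 and $Y_i=1$. The kernel $k$ is a Lipschitz probability density supported in the unit disc, and $n^{-1/2}\le b\le n^{-1/3}$. Put $v=f(z_0)$.

*Image model.* The unit square is divided into $n$ square pixels with centers $X_i$, and $Y_i=f(X_i)+e_i$, with $f$ bounded. The errors are i.i.d., with mean 0, variance $v>0$ and $\mathbb Ee^{c|e_1|}<\infty$ for some $c>0$. Here $b=n^{-1/2}$ and $k$ is the indicator of $[-\frac12,\frac12)^2$, so that $f_n$ is the raw image. The level $t$ is any real number, and Per and TV are taken relative to the open unit square.

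In both models Per is the Euclidean perimeter and $\operatorname{TV}(u)=\int|Du|$. We assume throughout that, for some $\delta_0>0$,

$$n^{-1/2+\delta_0}\le\lambda=O(n^{-2/7}).$$

## 3. Local magnification and the limiting problem

We impose the following condition at an interior point $z_0$ of the domain.

**(S)** Near $z_0$, the gradient of $f$ is Hölder continuous and non-zero, and the level curve through $z_0$ has Hölder continuous curvature. In the image model, the slope $\omega_0$ of this curve at $z_0$ is Diophantine: for some $c,r>0$, $|\omega_0-p/q|\ge cq^{-r}$ for all integers $p$ and $q\ge1$.

The last requirement holds for almost every slope. It prevents the curve from lining up with the pixels.

Write $a=|\nabla f(z_0)|$. Let $\mathbf e_2=-\nabla f(z_0)/a$ be the outer normal and $\mathbf e_1$ a unit tangent. Let $\kappa$ be the curvature at $z_0$, positive if the level set is a disc. For twice differentiable $f$, $\kappa=-\operatorname{div}(\nabla f/|\nabla f|)(z_0)$. Define

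$$L=\Big(\frac\lambda a\Big)^{1/2},\qquad \varepsilon=\Big(\frac v{nLa^2}\Big)^{1/3},\qquad \vartheta_n=\frac{\kappa L^2}\varepsilon .$$

Then $\lambda=O(\varepsilon)$, so $\vartheta_n$ is bounded. It tends to 0 if $\lambda=o(n^{-2/7})$. The local magnification map is

$$\tau_n(z_0+Lx\,\mathbf e_1+\varepsilon y\,\mathbf e_2)=(x,y).$$

Unlike the map in [8, 13], it also stretches the tangential direction.

We now regularize (2). A *smoothing density of width* $\beta$ is a Lipschitz probability density $\chi$ on $\mathbb R$ that vanishes outside $[-\beta,\beta]$. Let $F$ be its distribution function. For $I=[x_0,x_1]$ and $h\in H^1(I)$, put

$$W_I^\chi(h)=\int_{I\times\mathbb R}\big[F(h(x)-y)-1_{\{y<0\}}\big]\,W(dx,dy).$$

Let $B(x,y)=\int_0^x\!\int\chi(y-y')\,W(dx',dy')$. Integrating by parts, as in [7], gives a version defined for all $h$ simultaneously:

$$W^\chi_I(h)=W_I^\chi(0)+\Big[\int_0^{h(x)}B(x,y)\,dy\Big]_{x_0}^{x_1}-\int_IB(x,h(x))\,h'(x)\,dx. \tag{3}$$

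The field $B$ is continuous. Over $I$ it is bounded by $(1+|y|)^{1/2}$ times a random variable with all moments finite. Hence, for $\mu\ge0$,

$$A_I(h)=W_I^\chi(h)-Q_I(h),\qquad Q_I(h)=\frac12\int_I(h'^2+\mu h^2),$$

attains its maximum for any prescribed boundary values, and the $H^1$ norm of a maximizer has all moments finite. Let $Z^{\chi,T}$ be the maximizer for $\mu=1$, $I=[-T,T]$ and zero boundary values. It is almost surely unique, by Lemma 1.

## 4. Main results

The first theorem gives a meaning to (2).

**Theorem 1.** *There is a continuous process $Z$ on $\mathbb R$ such that, whenever $T_n\to\infty$ and the widths of $\chi_n$ tend to 0,*

$$\mathbb E\sup_{|x|\le M}|Z^{\chi_n,T_n}(x)-Z(x)|^q\to0\qquad\text{for all }M,q<\infty .$$

*The process $Z$ is stationary, has finite moments of all orders and has the same law as $-Z$. Its finite-dimensional distributions are equivalent to Lebesgue measure.*

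The next two theorems are our main results. They hold in both models.

**Theorem 2.** *Assume (S). Let $t_n=f(z_0)+a\varepsilon u$, with $u\in\mathbb R$ fixed, and let $K_n(t_n)$ be any solution of (1). There are rectangles increasing to $\mathbb R^2$ in which, with probability tending to 1, $\tau_nK_n(t_n)$ is the subgraph of a function $h_n$, up to a null set. Moreover,*

$$\big\{h_n(x)+\tfrac12\vartheta_nx^2+u+\vartheta_n\big\}_{x\in\mathbb R}\ \xrightarrow{d}\ Z$$

*in the topology of locally uniform convergence. For finitely many distinct points $z_0$, the convergence is joint and the limits are independent.*

The magnified true boundary is asymptotically $y=-\frac12\vartheta_nx^2-u$. So the estimated boundary lies at signed distance about $\varepsilon Z(x)-\lambda\kappa/a$ from the true one.

Let $\hat f_n(z_0)$ be any value between the essential lower and upper limits of $\hat f_n$ at $z_0$.

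**Theorem 3.** *Under (S),*

$$n^{1/3}\lambda^{1/6}\big(\hat f_n(z_0)-f(z_0)+\lambda\kappa\big)\ \xrightarrow{d}\ v^{1/3}a^{1/2}Z(0).$$

The local errors add up to a deterministic global error. Write $|\cdot|$ for area and $\nu$ for arc length.

**Theorem 4.** *In the density model, let $f$ have bounded support and let $K=K(t)$, $t>0$. Assume that (S) holds at every point of $\partial K$, and that $|f-t|$ is bounded away from 0 outside every neighborhood of $\partial K$. If $n^{2/7}\lambda\to c\in(0,\infty)$, then*

$$n^{2/7}\,|K_n(t)\triangle K|\ \xrightarrow{P}\ \int_{\partial K}\mathbb E\,\Big|\frac{t^{1/3}}{c^{1/6}a(z)^{1/2}}\,Z(0)-\frac{c\,\kappa(z)}{a(z)}\Big|\,d\nu(z).$$

**Remark 1.** The set $K$ need not be convex or connected, and the limits do not depend on $k$ or $b$. The rate $n^{-2/7}$ is the minimax rate for planar level sets with twice differentiable boundary, across which the density changes linearly [26]. If $f$ itself is twice differentiable, kernel estimators converge faster.

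**Remark 2.** We have no closed form for the law of $Z(0)$. The proofs do not cover higher dimensions, rational slopes in the image model, or the anisotropic penalty that sums absolute differences of neighboring pixels.

**Example 1** (Confidence intervals). Take $\lambda=o(n^{-2/7})$ in the density model. Split the sample into $m$ equal parts and compute the estimator at $z_0$ from each. Since $Z(0)$ is symmetric and has no atoms, the range of the $m$ values covers $f(z_0)$ with limiting probability $1-2^{1-m}$. This is the device of [15]. No derivative of $f$ has to be estimated.

**Example 2** (Testing a set). With the same $\lambda$, consider the hypothesis $K(t)=K_0$. Fix distinct points $z_1,\dots,z_m$ of $\partial K_0$. Under the hypothesis and (S), the indicators of $\{z_j\in K_n(t)\}$ converge in law to independent fair coin tosses. A sign test is therefore asymptotically distribution-free.

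Suppose instead that the test points lie at signed normal distances $\varepsilon y_j$ from fixed points of the true boundary, with $\varepsilon$ evaluated at those points. The success probabilities then tend to $\mathbb P(Z(0)>y_j)$, which differs from $\frac12$ whenever $y_j\ne0$. This gives the local power.

## 5. Proofs

We write $\|\cdot\|_q$, $q\ge2$, for the $L^q$ norm of a random variable. Hölder norms include the supremum norm. The constants $c,C>0$ may change from line to line.

### 5.1. Estimates for the Gaussian problem

For $p\in\mathbb R^2$, let $V_I(p)$ be the maximum of $A_I$ with boundary values $p$. If $g$ has these boundary values, its *excess* is $V_I(p)-A_I(g)$. Let $g_p$ solve $g''=\mu g$ on $I$ with boundary values $p$. A *load* is a finite signed measure $\varphi$, which adds $\varphi(h)=\int h\,d\varphi$ to the criterion. We omit $I$ when it is $[0,1]$, and put

$$\mathcal M(\varphi)=\max_{u\in H_0^1}\{A(u)+\varphi(u)\}-A(0).$$

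We use four facts.

*Scaling.* Dividing $x$, $y$ and $A_I$ by the length $\ell$ of $I$ gives the problem on a unit interval, with $\mu$ replaced by $\mu\ell^2$ and $\beta$ by $\beta/\ell$.

*Shearing.* For deterministic $g\in H^1$, the noise $W^g(x,y)=W(x,y+g(x))$ is white. If $A^g$ is its criterion and $\langle g,u\rangle=\int(g'u'+\mu gu)$, then

$$A(g+u)=A(g)+A^g(u)-A^g(0)-\langle g,u\rangle. \tag{4}$$

Let $g$ maximize $\varphi-Q$ with boundary values $p$. By (4), the maximizer of $A+\varphi$ with these boundary values has the law of $g+h$, where $h$ is the maximizer for $\varphi=0$, $p=0$. For $p=0$ we also get $\mathbb E\mathcal M(\varphi)-\mathbb E\mathcal M(0)=\frac12\varphi(g)$.

*Comparison.* By (3),

$$A(g\vee h)+A(g\wedge h)=A(g)+A(h). \tag{5}$$

Hence raising the boundary values, or adding a term $\int\Theta(x,h(x))\,dx$ with $\Theta$ non-decreasing in $h$, raises the maximizer. It suffices that one of the two maximizers be unique.

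*Concentration.* The Malliavin gradient of a maximum $\max_h\{W(\phi_h)+c_h\}$ is $\phi_h$ at the maximizer. If $\Pi$ is an orthogonal projection of $L^2(\mathbb R^2)$, the Gaussian Poincaré inequalities [22] state that

$$\|U-\mathbb E(U\mid(1-\Pi)W)\|_q\le C\sqrt q\,\big\|\,\|\Pi\nabla U\|_{L^2}\big\|_q,\qquad \operatorname{Var}\mathbb E(U\mid\Pi W)\le\mathbb E\|\Pi\nabla U\|_{L^2}^2. \tag{6}$$

For $U=\mathcal M(\varphi)$ the gradient is $F(h(x)-y)-F(-y)$. The integral of its square in $y$ is at most $|h(x)|$.

**Lemma 1.** *On $[0,1]$ with zero boundary values, the maximizer $h$ is almost surely unique. With an absolute constant $C$, for all $x\in[0,1]$ and $\gamma\ge0$,*

$$\big\|\,\|h\|_{C^{1/3}}\big\|_q\le Cq^{1/3},\qquad \mathbb E\sup\{|g(x)-h(x)|:g\in H_0^1\text{ has excess}\le\gamma\}\le C\sqrt\gamma .$$

*Proof.* If $g$ has excess at most $\gamma$, then, for $\sigma>0$,

$$\pm\sigma\varphi(g)\le\mathcal M(\pm\sigma\varphi)-\mathcal M(0)+\gamma. \tag{7}$$

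Take $\varphi=\delta_x$. By shearing, the possible values of $g(x)$ lie in an interval of expected length at most $\sigma+2\gamma/\sigma$. Optimizing $\sigma$ gives the second bound, and uniqueness.

Now take $\varphi=\delta_x-\delta_{x'}$ and $\sigma=r|x-x'|^{-1/2}$. The deterministic maximizer for the load $\sigma\varphi$ is bounded by $r$, and the right side of (7), with $\gamma=0$, has mean at most $r^2/2$. Put $m_q=\sup_x\|h(x)\|_q<\infty$. By (6),

$$\|h(x)-h(x')\|_q\le|x-x'|^{1/2}\Big(\frac r2+\frac{C\sqrt{q(m_q+r)}}r\Big).$$

The choice $x'=0$, $r=m_q$ gives $m_q\le Cq^{1/3}$. Then take $r=q^{1/3}$ and apply Kolmogorov's continuity criterion. ∎

Until the end of the proof of Proposition 1, we assume $\mu\le\mu_0$. Constants may depend on $\mu_0$, but not on the smoothing density. A tilde refers to a second smoothing density $\tilde\chi$, used with the same $W$. Put

$$G_I(p)=V_I(p)-A_I(g_p),\qquad \Delta_I(p)=\frac{V_I(p)-\tilde V_I(p)}{|I|}.$$

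By shearing, both fields are stationary in $p$.

**Lemma 2.** *The $C^{1/4}([0,1]^2)$ norm of $G-\mathbb EG$ has $L^q$ norm at most $Cq^{2/3}$. The same holds for $\Delta-\mathbb E\Delta$ if both widths are at most 1.*

*Proof.* The value at $p=0$ is controlled by (6) and Lemma 1. Let $d=|p|\le2$. Let $g$ be the piecewise linear function with boundary values $p$ that vanishes except on the two end intervals of length $d^{2/3}/4$. By (4), $V(p)=A(g)+\mathcal M^g(\varphi)$, where $\mathcal M^g$ is computed from $W^g$. The load $\varphi=-\langle g,\cdot\rangle$ has total mass at most $Cd^{1/3}$.

Given the noise away from the end intervals, $\mathcal M^g(\varphi)$ and $\mathcal M(\varphi)$ have the same law. So (6) and Lemma 1 give

$$\|\mathcal M^g(\varphi)-\mathcal M(\varphi)\|_q\le Cq^{2/3}d^{1/3}.$$

Evaluating $\varphi$ at the two maximizers gives the same bound for $\mathcal M(\varphi)-\mathcal M(0)$. It also holds for the Gaussian variable $A(g)-A(g_p)$. Thus $\|G(p)-G(0)\|_q\le Cq^{2/3}|p|^{1/3}$, and stationarity and Kolmogorov's criterion apply.

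Finally, $\Delta-G+\tilde G$ is a Gaussian field of bounded variance whose increments have variance at most $C|p-p'|$. ∎

For dyadic $J\subset[0,1]$, let $m_J=\mathbb EG_J$ and define $U_J$ by

$$V_J(p)=W_J^\chi(0)+m_J-Q_J(g_p)+U_J(p). \tag{8}$$

Put $R=\sup_{J,p}|U_J(p)|/(1+|p|)$.

**Lemma 3.** *We have $\|R\|_{20}\le C$. Suppose that $g\in H^1[0,1]$ has excess at most $M$, and that $|g|\le1$ at some point of $[0,\frac14]$ and at some point of $[\frac12,1]$. Then $\|g\|_{C^{1/2}}\le C(1+M+R)$.*

*Proof.* We have $U_J(p)=G_J(p)-m_J+W_J^\chi(g_p)-W_J^\chi(0)$. Let $\ell=|J|$. By Lemma 2 and scaling, the supremum of $|U_J|$ over a square of side $\ell$ containing $p$ has $L^{20}$ norm at most $C(\ell(1+|p|))^{1/2}$. Divide by $1+|p|$ and sum the 20th powers over a tiling by such squares and over all $J$. This proves the first claim.

Let $J_1,J_2$ be the halves of $J$. Let $d_J$ be the difference, at the midpoint of $J$, between $g$ and the solution of $u''=\mu u$ that equals $g$ on $\partial J$. At the boundary values of $g$ we have $V_{J_1}+V_{J_2}\ge V_J-M$. Also $m_{J_1}+m_{J_2}\le m_J$, by concatenation. Hence (8) gives

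$$2d_J^2/|J|\le M+CR(1+\|g\|_\infty)=:\Lambda .$$

If $p$ denotes the boundary values of $g$, then $g-g_p=\sum_Jd_Ju_J$, where $u_J$ is supported in $J$, bounded by 1 and $C/|J|$-Lipschitz. Summing over scales gives $\|g-g_p\|_{C^{1/2}}\le C\sqrt\Lambda$. The condition at the two points gives $|p|\le C(1+\sqrt\Lambda)$. So $\|g\|_{C^{1/2}}\le C(1+\sqrt\Lambda)$, and the claim follows. ∎

From now on, $h$ is the maximizer on $[0,1]$ with zero boundary values. Write $\operatorname{av}_j$ for the average over the dyadic intervals $I$ of length $\ell=2^{-j}$. Let $c_I\in\mathbb Z^2$ be the integer part of $h|_{\partial I}/\ell$. The next lemma limits the extent to which $h$ can select atypical parts of the noise.

**Lemma 4.** *For such $I$ and $c\in\mathbb Z^2$, let $\xi_{I,c}$ depend only on the noise in $I\times\mathbb R$, with $\mathbb Ee^{\xi_{I,c}}\le e^M$. Then $\mathbb E\operatorname{av}_j\xi_{I,c_I}\le M+C$, uniformly in $j$.*

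*Proof.* Let $b_j$ be $2^{-j}$ times the expected sum of the absolute slope changes of the polygon that interpolates $h$ at mesh $2^{-j}$. An integer sequence $(y_i)$ with $y_0=y_{2^j}=0$ is determined by its second differences. So, by independence,

$$\mathbb E\sum_{(y_i)}\exp\Big(\sum_i\xi_{I_i,(y_{i-1},y_i)}-\sum_i|y_{i+1}-2y_i+y_{i-1}|\Big)\le(3e^M)^{2^j}.$$

Jensen's inequality gives

$$\mathbb E\operatorname{av}_j\xi_{I,c_I}\le M+b_j+4. \tag{9}$$

It remains to bound $b_j$. Let $d_I$ be the deviation of $h$ from its chord at the midpoint of $I$. Then

$$b_{j+1}\le\tfrac12b_j+4\,\mathbb E\operatorname{av}_j|d_I|/\ell .$$

By comparison, $h$ lies on $I$ between the maximizers with boundary values $\ell c_I$ and $\ell c_I+(\ell,\ell)$. Shearing and Lemma 1 therefore give $|d_I|/\ell\le\zeta_{I,c_I}+C\|h\|_\infty$, where $\zeta_{I,c}$ depends only on the noise over $I$ and $\|\zeta_{I,c}\|_q\le Cq^{1/3}$. Apply (9) to $16\zeta_{I,c}$. This yields $b_{j+1}\le\frac34b_j+C$, and $b_0=0$. ∎

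### 5.2. Proof of Theorem 1

We measure the disagreement between two smoothing densities by the cost of making their maximizers meet. Divide $I$ into $2^k$ equal intervals $J$ and put

$$D_I^k(p)=\frac1{|I|}\Big[(V_I+\tilde V_I)(p)-\max_g\sum_J(V_J+\tilde V_J)(g|_{\partial J})\Big]\ge0,$$

where $g$ has boundary values $p$. By (4), this field is stationary in $p$. We abbreviate $D^k_I(h|_{\partial I})$ to $D_I^k(h)$, and similarly for $\Delta_I$.

The key step is that disagreement at fixed boundary values forces disagreement along $h$.

**Lemma 5.** *For $k\ge1$ and $\alpha\in(0,1)$ there are $c_*,\beta_*>0$ such that the following holds for every $j\ge2$. If both widths are at most $\beta_*2^{-j}$, and $\mathbb E[D_I^k(0)\wedge1]\ge\alpha$ for $|I|=2^{-j}$, then $\mathbb E\operatorname{av}_jD_I^k(h)\ge c_*$.*

*Proof.* Let $I^*$ be a dyadic interval of length $2^{2-j}$, let $I$ be its second quarter, and fix $c\in\mathbb Z^2$. Shear the noise over $I^*$ by the solution of $g''=\mu g$ with boundary values $|I^*|c$. Rescale so that $I^*=[0,1]$ and $I=[\frac14,\frac12]$. By (4), the shear changes the criterion only by terms that depend on the values at $\partial I^*$, so excesses on $I^*$ are unchanged. In these coordinates, $c_{I^*}=c$ means $h|_{\partial I^*}\in[0,1)^2$. Write $D(p)=D_I^k(p)\wedge1$.

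*Step 1: $D$ nearly depends on finitely many Gaussian variables.* If $D(p)<1$, the two curves that realize the inner maximum have bounded excess on $I$. For small $p$, Lemma 3 on $I$ bounds their Hölder norms by a variable of bounded $L^{20}$ norm. By Lemma 2, the fields $V_J,\tilde V_J$ are equicontinuous in probability on bounded sets. Therefore

$$\mathbb E\Big[D(0)-\inf_{|p|_\infty\le\eta}D(p)\Big]\to0\qquad(\eta\to0),$$

uniformly in $j$ and in the smoothing densities.

Let $\Pi$ project onto the step functions of mesh $1/(4r)$ on $I\times[-r,r]$, where $r\in\mathbb N$. Up to a constant factor, $\nabla D(0)$ is a sum of two functions of the form $F(g_1(x)-y)-F(g_2(x)-y)$, one for each smoothing density, with curves bounded as above. For bounded Hölder norms and widths, such functions form a relatively compact subset of $L^2$. So (6) gives $\operatorname{Var}\mathbb E(D(0)\mid(1-\Pi)W)\to0$ as $r\to\infty$, again uniformly.

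Given $\eta_0>0$, we can thus fix $\eta\in(0,1)$ small and $r$ large so that

$$\mathbb E\Big(\inf_{|p|_\infty\le\eta}D(p)\ \Big|\ (1-\Pi)W\Big)\ge\frac\alpha2 \tag{10}$$

with probability at least $1-\eta_0/2$.

*Step 2: resampling.* Let $\Psi$ be smooth, with $0\le\Psi\le1$, equal to 1 on $[-\eta/4,\eta/4]$ and to 0 outside $[-\eta/2,\eta/2]$. For small $\rho$, put

$$\Sigma=[\tfrac14-\rho,\tfrac14]\cup[\tfrac12,\tfrac12+\rho],\qquad \psi(x,y)=\rho^{-1}1_\Sigma(x)\Psi'(y).$$

Adding $\sigma\psi$ to the noise adds $\sigma\mathcal R(g)$ to $A(g)$, up to a constant, where

$$\mathcal R(g)=\rho^{-1}\int_\Sigma(\Psi*\chi)(g(x))\,dx\in[0,2].$$

Take $\beta_*\le\eta/8$. Let $\mathcal G_c$ be the event that (10) holds and that $R$, $\|\Pi W\|_{L^1}$ and $|W(\psi)|/\|\psi\|_{L^2}$ are at most $M$. Choose $M$, independently of $\rho$, so that $\mathbb P(\mathcal G_c)\ge1-\eta_0$ and $\mathbb P(\|\Pi W\|_{L^1}>M)\le\alpha/8$.

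Obtain a new white noise $W^*$ by resampling $\Pi W$ and $W(\psi)$. Then $W^*-W=\Pi W^*-\Pi W+\sigma\psi$ for a random $\sigma$. Fix $M_1>0$. Given $W\in\mathcal G_c$, the event

$$\|\Pi W^*\|_{L^1}\le M,\qquad \inf_{|p|_\infty\le\eta}D(p;W^*)\ge\frac\alpha4,\qquad M_1\le\sigma\le M_1+1 \tag{11}$$

has probability at least some $c_0>0$. Indeed, the first two conditions have joint probability at least $\alpha/8$, and they are conditionally independent of the third.

*Step 3: steering.* Suppose that $c_{I^*}=c$ and that $\mathcal G_c$ and (11) hold. Change $h$ inside $I^*$ to the best curve $h_1$ that vanishes at $\frac14$ and $\frac12$. By (8), this costs at most

$$C(1+M)+m_{[0,1]}-m_{[0,1/4]}-m_I-m_{[1/2,1]}.$$

The combination of the $m_J$ is at most $C$. To see this, split the maximizer on $I^*$ with zero boundary values at $\frac14$ and $\frac12$, apply (8) and take expectations. By Lemma 3, $\mathcal R(h_1)=2$ when $\rho$ is small.

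Let $h^*$ be the maximizer on the whole original interval for the noise $W^*$. The change in $\Pi W$ alters the criterion of any curve by at most $2M$. Comparing $h^*$ with $h_1$, we get, for the old criterion on the whole interval,

$$0\le A(h)-A(h^*)\le C(1+M)-\sigma\big(2-\mathcal R(h^*)\big).$$

Choose $M_1>C(1+M)$. Then $\mathcal R(h^*)>1$, so $|h^*|\le5\eta/8$ somewhere in each component of $\Sigma$. Also, $h^*$ has excess at most $C(1+M)$ on $I^*$ for the old noise. By Lemma 3, $|h^*|\le\eta$ on $\partial I$ if $\rho$ is small enough in terms of $M$ and $\eta$. Since $W^*$ and $W$ have the same law,

$$\mathbb P\big(|h|\le\eta\text{ on }\partial I,\ D_I^k(h)\ge\alpha/4\big)\ge c_0\,\mathbb P(c_{I^*}=c,\ \mathcal G_c).$$

*Step 4: summation.* For small $\eta$, the events on the left are disjoint for different $c$, because the shearing functions are uniformly separated on $\partial I$. Hence

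$$\mathbb P\big(D_I^k(h)\ge\alpha/4\big)\ge c_0\,\mathbb P(\mathcal G_{c_{I^*}}).$$

Apply Lemma 4 to $\log(1/\eta_0)$ times the indicator of the complement of $\mathcal G_c$. The average over $I^*$ of $1-\mathbb P(\mathcal G_{c_{I^*}})$ is then at most $C/\log(1/\eta_0)$. This is below $\frac12$ if $\eta_0$ was chosen small enough. ∎

**Proposition 1.** *As the widths of $\chi$ and $\tilde\chi$ tend to 0, $\mathbb E\|h-\tilde h\|_{L^1}\to0$.*

*Proof.* We first claim that

$$\mathbb E[D^k(0)\wedge1]\le\alpha<1\quad\Longrightarrow\quad\mathbb E\|h-\tilde h\|_{L^1}\le C(\alpha^{1/4}+2^{-k/3}). \tag{12}$$

Outside an event of probability $\sqrt\alpha$, there are two curves, of excess at most $\sqrt\alpha$ for $A$ and $\tilde A$ respectively, that agree at all multiples of $2^{-k}$. Lemma 1 and the Cauchy–Schwarz inequality give $\mathbb E|h(x)-\tilde h(x)|\le C\alpha^{1/4}$ at these points. The Hölder bound handles the other points.

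Since $h$ maximizes $A$ on every subinterval, using it as the competitor in $D_I^k$ gives

$$0\le\operatorname{av}_jD_I^k(h)\le\operatorname{av}_{j+k}\Delta_I(h)-\operatorname{av}_j\Delta_I(h). \tag{13}$$

Thus $\operatorname{av}_j\Delta_I(h)$ increases with $j$. Likewise $\operatorname{av}_j\Delta_I(\tilde h)$ decreases, and the two agree at $j=0$. Call their difference $\Lambda_j$. Let $\beta$ bound both widths. If $\beta\le2^{-j}$, Lemmas 2 and 4, applied to $h$ and to $\tilde h$, give $\mathbb E\Lambda_j\le C$. Notice that the possibly large constant $\mathbb E\Delta_I$ cancels.

Fix $k\ge2$ and $\alpha$. Summing (13), we find, for any $m$ and small enough $\beta$,

$$\sum_{j=k,2k,\dots,mk}\mathbb E\operatorname{av}_jD_I^k(h)\le\mathbb E\Lambda_{(m+1)k}\le C.$$

Take $m>C/c_*$. For small $\beta$, Lemma 5 shows that $\mathbb E[D_I^k(0)\wedge1]<\alpha$ at one of these levels $j$. At that level, (12) on $I$ and (6) give

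$$\operatorname{Var}\Delta_I(0)\le C(\alpha^{1/4}+2^{-k/3}+2^j\beta).$$

Let $\xi_{I,c}$ be the supremum of $|\Delta_I-\mathbb E\Delta_I|$ over $2^{-j}(c+[0,1]^2)$. By stationarity and Lemma 2, for any $\theta>0$ we have $\mathbb Ee^{\theta\xi_{I,c}}\le e$ once the variance above is small enough. Lemma 4 then gives $\mathbb E\Lambda_j\le C/\theta$.

Finally, $D^j_{[0,1]}(0)\le\Lambda_j$ by (13). So (12) gives $\mathbb E\|h-\tilde h\|_{L^1}\le C(\theta^{-1/4}+2^{-k/3})$. Choose $\theta$ large, then $k$ large and $\alpha$ small, and then $\beta$ small. ∎

*Proof of Theorem 1.* For fixed $T$, scaling and Proposition 1 show that $Z^{\chi,T}$ is Cauchy in $L^1$ as the width tends to 0. On intervals of length at least 1,

$$\|g\|_\infty\le C\|g\|_{C^{1/3}}^{3/4}\|g\|_{L^1}^{1/4}. \tag{14}$$

With Lemma 1, this gives uniform convergence, in every $L^q$.

To let $T\to\infty$, let $h^\pm$ be the maximizers on $[-T,T]$ with boundary values $\pm M$ and loads $\pm w\,dx$, where $M\ge w\ge0$. By shearing,

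$$h^\pm\overset d=Z^{\chi,T}\pm\Big(w+(M-w)\frac{\cosh x}{\cosh T}\Big). \tag{15}$$

Let $Z^J$ be the maximizer with zero boundary values on an interval $J$, where $[-T,T]\subset J\subset[-3T,3T]$. By Lemma 1, its $C^{1/3}$ norm has $L^q$ norm at most $Cq^{1/3}T$. Take $w=0$ and $M=T^2$. Outside an event of probability $Ce^{-cT^3}$, both $Z^J$ and $Z^{\chi,T}$ lie between $h^-$ and $h^+$. So (14) and (15) give

$$\Big\|\sup_{|x|\le T/2}|Z^J(x)-Z^{\chi,T}(x)|\Big\|_q\le C_qe^{-c_qT},$$

uniformly in $\chi$. This is summable along $T,2T,4T,\dots$, which proves the convergence and the moment bounds. Taking for $J$ a translated interval proves stationarity. The covariance of $W^\chi(h)-W^\chi(0)$ is invariant under $h\mapsto-h$, which proves symmetry.

For the last assertion, let $g\in C_c^\infty(\mathbb R)$ and $\varphi=g-g''$. Consider two maximizers on $[-T,T]$. The first has load $\varphi\,dx$, and has the law of $Z^{\chi,T}+g$ for large $T$. The second has no load, and noise $W+\varphi(x)1_{\{|y|\le M\}}$.

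Both lie between the maximizers with loads $\pm|\varphi|\,dx$. If these stay within $M-1$ of zero on the support of $\varphi$, and $\beta\le1$, the two criteria differ by a constant on the curves between them. The two maximizers then coincide. This has probability tending to 1 as $M\to\infty$, uniformly in $\chi$ and $T$.

By the Cameron–Martin theorem, the second maximizer has a limit law that is absolutely continuous with respect to that of $Z$. Hence so is the law of $Z+g$. The null sets of each finite-dimensional distribution are thus translation invariant, so it is equivalent to Lebesgue measure. ∎

### 5.3. The estimated boundary is a graph

An event holds *with overwhelming probability* if its complement has probability $O(n^{-M})$ for every $M$. We write $U_n\prec V_n$ if, for every $\delta>0$, $|U_n|\le n^\delta V_n$ with overwhelming probability. Put $s=\varepsilon/L$ and $\beta=b/\varepsilon$. Then

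$$s+\beta\le n^{-c},\qquad (v/n)^{1/2}=\lambda s^{3/2}.$$

For small $\delta>0$, let $T=n^\delta$ and $\mathcal W=[-T,T]\times[-T^5,T^5]$.

**Proposition 2.** *Let $t=f(z_0)+O(\varepsilon)$ and let $\delta$ be small enough. With overwhelming probability, for every solution $E$ of (1), the set $\tau_nE$ is, within $\mathcal W$, the subgraph of a $C^1$ function $h_n$ with $|h_n|+|h_n'|\le T^3$.*

*Proof.* Since $f_n$ is bounded, $E$ is an almost minimizer of perimeter. In the plane, such a set has a version whose boundary is an embedded $C^1$ curve, with $E$ on one side [18, Part III].

Let $U$ be a small fixed disc centered at $z_0$, and $U'$ the concentric disc of half the radius. Put $\rho=T^{1/20}$, $\eta_n=f_n-\mathbb Ef_n$ and $d_n=\mathbb Ef_n-t$. On $U$, $d_n=f-f(z_0)+O(\varepsilon)$.

*Step 1: the noise.* Bernstein's inequality gives $\sup_U|\eta_n|\le Cn$ with overwhelming probability. It also gives

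$$\int_S\eta_n\prec n^{-1/2}|S|^{1/2}$$

for each triangle $S\subset U$, because the variance is at most $C|S|/n$ and each observation has weight at most $Cn^{-1}\min(1,|S|/b^2)$. By a net of mesh $n^{-10}$ and the supremum bound, the estimate holds for all triangles simultaneously. The rest of the proof is deterministic.

Let $\gamma$ be an arc in $U$ of length $\ell\le n^2$, whose chord has length $\ell(1-\theta^2)$. Call $\theta$ its *defect*. Let $w_\gamma$ be the winding number function of $\gamma$, closed up by its chord.

Repeated bisection by arc length writes $w_\gamma$ as a sum of signed indicators of triangles. At level $j$, the squared defects $\theta_i^2$ of the $2^j$ subarcs have average at most $\theta^2$, and the triangles have areas at most $4^{-j}\ell^2\theta_i$. Use the triangle bound on the first $C\log n$ levels and the supremum bound on the rest. This gives

$$\|w_\gamma\|_{L^1}\le2\ell^2\theta,\qquad \Big|\int w_\gamma\eta_n\Big|\le\rho^{1/2}\lambda s^{3/2}\ell\,\theta^{1/2}. \tag{16}$$

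Apply this to closed curves; those longer than $n^2$ are handled by the supremum bound. Mollification and the coarea formula then give, for $u$ of bounded variation with support in $U$,

$$\Big|\int u\,\eta_n\Big|\le\frac\lambda4\operatorname{TV}(u). \tag{17}$$

*Step 2: flatness.* By the coarea formula, $1_E$ minimizes $\mathcal J(u)=\lambda\operatorname{TV}(u)-\int(f_n-t)u$ among functions with values in $[0,1]$.

Call a disc in $U$ of radius $r$ *small* if $r|d_n|\le\lambda$ on it. For changes within a small disc, the restriction to $[0,1]$ can be dropped. Indeed, let $e$ be the part of $u$ removed by truncation to $[0,1]$. Truncation lowers the total variation by $\operatorname{TV}(e)$. By (17) and $\|e\|_{L^1}\le\frac r2\operatorname{TV}(e)$, it changes the linear term by at most $\frac34\lambda\operatorname{TV}(e)$.

Let $\gamma$ be an arc of $\partial E$ with $E$ on its left, and $\gamma'$ another arc with the same endpoints, both in a small disc. The competitor $1_E-(w_\gamma-w_{\gamma'})$ gives

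$$\lambda\big(\nu(\gamma)-\nu(\gamma')\big)\le\int(w_\gamma-w_{\gamma'})(d_n+\eta_n). \tag{18}$$

Suppose that $\gamma$ has length $\ell$, that $|d_n|\le m$ on its convex hull, and that $q=\ell m/\lambda\le\rho^{-2}$. Taking chords in (18) and using (16), we see that every subarc has defect at most $C(\rho^{1/3}s+q)$. By the supremum bound, a subarc of length $\ell'$ also has defect at most $Cn\ell'/\lambda$. The chord directions of an arc and of either half differ by at most $C$ times the defect. Summing over bisections, we conclude that

$$\text{the tangent direction varies by at most }\rho(s+q)\text{ along }\gamma. \tag{19}$$

In particular, $\gamma$ is not closed. Since $d_n$ is bounded, every point of $\partial E$ near $U'$ is therefore the midpoint of an arc of $\partial E$ of length $\lambda\rho^{-3}$.

*Step 3: rough localization.* Let $r=L\log^2n$, and suppose that $d_n\le-3\lambda/L$ on the disc with center $z$ and radius $r$. Put $\phi=(e^{-|\cdot-z|/L}-e^{-r/L})_+$. The inequality $\mathcal J((1-\phi)1_E)\ge\mathcal J(1_E)$ and (17) give

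$$\frac34\int_{\partial E}\phi\,d\nu+\frac3L\int_E\phi\le\frac54\int_E|\nabla\phi|\le\frac5{4L}\int_E\phi+\frac{Cr^2}Le^{-\log^2n}.$$

Both integrals on the left are thus smaller than any power of $n^{-1}$. By the end of Step 2, $z$ is exterior to $E$. The same argument applies to the complement of $E$. Hence $E$ agrees with $\{f>f(z_0)\}$ at all points of $U'$ farther than $CL\log^2n$ from the level curve.

*Step 4: sharp localization.* Use coordinates $(z_1,z_2)$ along $\mathbf e_1,\mathbf e_2$, with origin $z_0$. Choose $C_0\ge1$ so that the level curve lies in $\{|z_2|\le\frac12C_0z_1^2\}$. We claim that

$$H:=\max_{\partial E\cap U'}\big(|z_2|-C_0z_1^2\big)\le\rho^6\varepsilon. \tag{20}$$

Suppose not, and let the maximum be attained at $z$. By symmetry, assume $z_2>0$. Step 3 shows that $m:=H+z_1^2\le CL\log^2n$, so $z$ is interior to $U'$. The part of $U'$ above the parabola $z_2=H+C_0z_1^2$ is connected and misses $\partial E$. By Step 3, it is exterior to $E$.

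Put $\ell=L\rho^{-3}$ and $q=\ell m/\lambda$. Then

$$c\rho^3s\le q\le C\rho^{-3}\log^2n .$$

The arc of $\partial E$ of length $4\ell$ centered at $z$ lies in a small disc. By the maximality of $H$, $|d_n|\le Cm$ on its convex hull. So (19) applies. In coordinates tangent and normal to the parabola at $z$, this arc contains the graph $\gamma$ of a function $g$ on $[-\ell,\ell]$, with $E$ below it and

$$g(0)=0,\qquad g(x)\le Cx^2,\qquad |g'|\le\theta:=C\rho q .$$

Let $\gamma'$ be the graph of $g(x)-d(1-|x|/\ell)$, where $d=c_1q\ell$ and $c_1$ is a small constant. Expanding the length,

$$\nu(\gamma')-\nu(\gamma)\le\frac d\ell\big(g(\ell)+g(-\ell)\big)+Cd\theta^3+\frac{d^2}\ell\le d\,(C\ell+C\theta^3+c_1q).$$

The region between the graphs has area $d\ell$. It lies within $C(\theta\ell+\ell^2)=o(m)$ of the parabola, so $d_n\le-cm$ on it, with $c$ independent of $c_1$. Insert this and (16) in (18), and divide by $\lambda d$:

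$$cq\le C\ell+C\theta^3+c_1q+\frac{C\rho^{1/2}s^{3/2}\theta^{1/2}}{c_1q}.$$

Now $\ell/q=\lambda/m\to0$ and $\theta^3/q\le C\rho^3q^2\to0$. The last term, divided by $q$, is $O(\rho(s/q)^{3/2})\to0$. With $c_1=c/2$ we have a contradiction, which proves (20).

*Step 5: a single graph.* By (20), the part of $\partial E\cap U'$ with $|z_1|\le2LT$ lies in $\{|z_2|\le m\}$, where now $m=C\varepsilon T^2=o(L)$. Apply (19) to arcs of length $L\rho^{-3}$, whose chords are confined to this strip. All tangents then have slope at most $C\rho^3T^2s$. So over $|z_1|\le LT$ the boundary consists of disjoint graphs that obey the asserted bounds.

Suppose there were two adjacent graphs. Add to $E$, or remove from it, the band between them over $|z_1|\le L$. This lowers the penalty by $(4+o(1))\lambda L$. By (17), it changes the linear term by at most $(1+o(1))\lambda L+CLm^2$, and $m^2=o(\lambda)$. This contradicts optimality. Since $E$ contains the region below the strip and misses the region above it, there is exactly one graph. ∎

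### 5.4. Gaussian approximation

Let $\xi=(a\varepsilon)^{-1}\eta_n\circ\tau_n^{-1}$ be the magnified noise. Draw a random displacement from the density $b^{-2}k(\cdot/b)$, and let $(U_1,U_2)$ be its magnification. Then $|U_1|\le\beta s$, and $U_2$ has a smoothing density $\chi_n$ of width $\beta$, bounded by $C/\beta$. In the image model, $\chi_n$ is Lipschitz because $\mathbf e_2$ is not parallel to an axis.

**Lemma 6.** *There is $c>0$ such that, for all small enough $\delta$, the data can be coupled with a white noise $W$ as follows. With probability at least $1-n^{-c}$, every $h\in H^1[-T,T]$ with graph in $\mathcal W$ and $\int h'^2\le n$ satisfies*

$$\Big|\int_{-T}^T\!\int_0^{h(x)}\xi\,dy\,dx-\big(W^{\chi_n}(h)-W^{\chi_n}(0)\big)\Big|\le n^{-c}\Big(T^5+\int|h'|\Big).$$

*Moreover, $\int\big((Z^{\chi_n,T})'\big)^2\prec T^5$.*

*Proof.* Let $N=nL\varepsilon$, and note that $N\ge1/(\beta^2s)$. Let $\zeta$ be the centered version of the measure $(vN)^{-1/2}\sum_iY_i\delta_{\tau_nX_i}$.

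In the density model, replace the observations in $\tau_n^{-1}(2\mathcal W)$ by a Poisson process of intensity $nf$. The total variation distance between the binomial$(n,p)$ and Poisson$(np)$ laws is at most $p$, so this can be done without changing them, except on an event of probability at most $n^{-c}$.

Tile the plane by squares $P$ of side $\omega=\beta n^{-3\gamma}$, where $\gamma>0$ is small and does not depend on $\delta$. Then $\omega\ge\beta s$ and $N\omega^2\ge n^c$. For the squares in $2\mathcal W$,

$$\operatorname{Var}\zeta(P)=\omega^2\big(1+O(n^{-c})\big).$$

In the density model this follows from the smoothness of $f$. In the image model, $\tau_n^{-1}P$ is a rectangle with sides $n^{-3\gamma}/s$ and $n^{-3\gamma}$, in pixel units. Count its lattice points column by column. For Diophantine $\omega_0$, any $m$ consecutive multiples of $\omega_0$ have discrepancy $O(m^{-c'})$ modulo 1 [16, Chapter 2, Theorem 3.2]. The relative error of the count is therefore $O(n^{-c})$ if $\gamma$ is small.

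A sum of $m$ i.i.d. variables with a finite exponential moment can be coupled with a normal variable of the same mean and variance, with error $O(\log m)$ in every $L^q$ [14]. Apply this independently in each square, and extend the normal variables to a white noise. We obtain $W$ such that the differences $\zeta(P)-W(P)$ are independent and centered, with $L^q$ norms at most $C_qn^{-c}\omega$.

Let $S\subset\mathcal W$ be a triangle of diameter $d$, and put

$$\phi(z)=\mathbb P\big(z+(U_1,U_2)\in S\big),\qquad \phi_0(z)=\mathbb P\big(z+(0,U_2)\in S\big).$$

Then $\int_S\xi=\zeta(\phi)$, and its Gaussian counterpart is $W(\phi_0)$. We claim that

$$\zeta(\phi)-W(\phi_0)\prec n^{-c}d,\qquad W(\phi_0)\prec d. \tag{21}$$

The second bound holds because $\|\phi_0\|_{L^2}^2\le|S|$.

If $d\le\beta n^{-\gamma}$, then $\phi,\phi_0\le Cd/\beta$. By Bernstein's inequality, each of $\zeta(\phi)$ and $W(\phi_0)$ is

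$$\prec d\,(d/\beta)^{1/2}+N^{-1/2}d/\beta\le d\,(n^{-\gamma/2}+s^{1/2}).$$

If $d>\beta n^{-\gamma}$, let $\bar\phi$ be the average of $\phi_0$ on each square. Let $S'$ be the $C\omega$-neighborhood of $\partial S$. On a square $P$, both $|\phi-\bar\phi|$ and $|\phi_0-\bar\phi|$ are at most

$$o_P=\inf_{z\in P}\mathbb P\big(z+(0,U_2)\in S'\big),\qquad\text{and}\qquad \sum_P\omega^2o_P^2\le|S'|\le C\omega d .$$

Hence $\zeta(\phi-\bar\phi)$ and $W(\phi_0-\bar\phi)$ are $\prec(\omega d)^{1/2}+N^{-1/2}\le n^{-c}d$. The Marcinkiewicz–Zygmund inequality gives $(\zeta-W)(\bar\phi)\prec n^{-c}\|\bar\phi\|_{L^2}\le n^{-c}d$. This proves (21).

By (3), $W(\phi_0)=\oint_{\partial S}B\,dy$. With overwhelming probability, $\|\xi\|_\infty$ and $\|B\|_{C^{1/3}}$ are at most $n^C$ on $\mathcal W$. So both triangle functionals are bounded by $n^Cd^{4/3}$, and a net of polynomial size makes (21) uniform in $S$.

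The signed region between 0 and $h$ is a sum of two signed triangles and of the triangles produced by dyadic interpolation of $h$. At each level, their diameters add up to at most the length of the graph. Use (21) on the first $C\log n$ levels and the bound $n^Cd^{4/3}$ on the rest. This proves the first assertion. It also shows, uniformly in $h$, that

$$W^{\chi_n}(h)-W^{\chi_n}(0)\prec T^5+\int|h'|.$$

Finally, $h=Z^{\chi_n,T}$ satisfies $\|h\|_\infty\prec T$ by Lemma 1, and $\frac12\int h'^2\le W^{\chi_n}(h)-W^{\chi_n}(0)$. Formula (3) first gives $\int h'^2\prec T^2/\beta$, so the last display applies to $h$. It yields $\int h'^2\prec T^5$. ∎

### 5.5. Proofs of Theorems 2–4

*Proof of Theorem 2.* Work on the events of Proposition 2 and Lemma 6, and let $A$ be the criterion on $[-T,T]$ with $\mu=1$ and $\chi=\chi_n$. Divide (1) by $aL\varepsilon^2$. Among curves in $\mathcal W$ with its boundary values, $h_n$ maximizes

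$$\int_{-T}^T\!\int_0^{h(x)}\Big(\xi+\frac{d_n\circ\tau_n^{-1}}{a\varepsilon}\Big)\,dy\,dx-\frac1{s^2}\int_{-T}^T\Big(\sqrt{1+s^2h'^2}-1\Big)\,dx .$$

By (S), uniformly on $\mathcal W$,

$$\frac{d_n\circ\tau_n^{-1}(x,y)}{a\varepsilon}=-\big(y+\tfrac12\vartheta_nx^2+u\big)+O(n^{-c}T^C).$$

The length term is at most $\frac12\int h'^2$ for every $h$. For $h_n$, it differs from this by at most $s^2T^C$. Hence $h_n$ maximizes

$$\Phi(h)=A(h)-\int\big(\tfrac12\vartheta_nx^2+u\big)h\,dx$$

up to an error $n^{-c}T^C$, among curves with its boundary values, $|h|\le T^4$ and $\int h'^2\le T^9$. The exponents $c$ and $C$ do not depend on $\delta$. So, for small $\delta$, the error is at most $w^2$, where $w=n^{-c/4}$.

The function $g(x)=-\frac12\vartheta_nx^2-\vartheta_n-u$ solves $g''=g+\frac12\vartheta_nx^2+u$. By (4), $\Phi(g+\phi)-A^g(\phi)$ depends only on the boundary values of $\phi$. Thus $\phi_n=h_n-g$ maximizes $A^g$ up to $w^2$ in the corresponding class.

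Define $Z^{\chi_n,T}$ and the curves $h^\pm$ of (15) from the noise $W^g$, with this $w$ and $M=2T^3$. By Lemmas 1 and 6, $\phi_n\wedge h^+$ is an admissible competitor for $\phi_n$ with overwhelming probability. By (5) and the optimality of $h^+$,

$$-w^2\le A^g(\phi_n)-A^g(\phi_n\wedge h^+)=A^g(\phi_n\vee h^+)-A^g(h^+)\le-w\int(\phi_n-h^+)_+ .$$

So $\int(\phi_n-h^+)_+\le w$. In the same way, $\int(h^--\phi_n)_+\le w$.

By comparison, $h^-\le Z^{\chi_n,T}\le h^+$. By (15), $\mathbb E(h^+-h^-)(x)\le3w$ for $|x|\le T/2$. Both $\phi_n$ and $Z^{\chi_n,T}$ have $C^{1/3}$ norm at most $T^C$. Markov's inequality and (14) now give, for small $\delta$ and some $c_2>0$,

$$\mathbb P\Big(\sup_{|x|\le T/2}|\phi_n(x)-Z^{\chi_n,T}(x)|>n^{-c_2}\Big)\le n^{-c_2}. \tag{22}$$

Theorem 1 gives the convergence. For distinct points the windows are eventually disjoint, so Lemma 6 can be carried out with independent white noises. ∎

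*Proof of Theorem 3.* Apply Theorem 2 to $K_n(t_n)=\{\hat f_n>t_n\}$. If $h_n(0)>0$, then $z_0$ is interior to this set and $\hat f_n(z_0)\ge t_n$. If $h_n(0)<0$, then $\hat f_n(z_0)\le t_n$. Along any subsequence on which $\vartheta_n\to\vartheta$, we have $h_n(0)\xrightarrow{d}Z(0)-\vartheta-u$. Since $u$ is arbitrary and $Z(0)$ has no atoms,

$$\frac{\hat f_n(z_0)-f(z_0)}{a\varepsilon}+\vartheta_n\ \xrightarrow{d}\ Z(0).$$

It remains to note that $a\varepsilon\vartheta_n=\lambda\kappa$ and $a\varepsilon=v^{1/3}a^{1/2}n^{-1/3}\lambda^{-1/6}$. ∎

*Proof of Theorem 4.* The set $K_n(t)$ lies in any disc that contains the support of $f_n$, since intersecting with the disc would otherwise improve (1). The noise bounds in the proof of Proposition 2 hold on any fixed disc, and the rest of that proof is deterministic. By compactness, it applies to all $z\in\partial K$ simultaneously, on an event $\mathcal G_n$ of overwhelming probability.

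On $\mathcal G_n$, Step 3 of that proof shows that $K_n(t)$ and $K$ agree away from $\partial K$. Near $\partial K$, the normal at $z$ meets $\partial K_n(t)$ exactly once, at signed distance $\varepsilon(z)h_{n,z}(0)$. Therefore

$$|K_n(t)\triangle K|=(1+o(1))\int_{\partial K}\varepsilon(z)\,|h_{n,z}(0)|\,d\nu(z).$$

The bound (22) is uniform in $z$. Define $\mathcal G_n$ using an exponent $\delta'<c_2/12$ in Proposition 2, so that $|h_{n,z}(0)|^4\le n^{c_2}$ on $\mathcal G_n$. By (22) and Theorem 1, the variables $|h_{n,z}(0)|1_{\mathcal G_n}$ then have uniformly bounded fourth moments.

By Theorem 2, they converge in law to $|Z(0)-\lim\vartheta_n(z)|$, with independent limits at distinct points. Dominated convergence shows that

$$n^{2/7}1_{\mathcal G_n}\int_{\partial K}\varepsilon(z)\,|h_{n,z}(0)|\,d\nu(z)$$

has mean tending to the stated limit and variance tending to 0. ∎
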